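\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ht}{\operatorname{ht}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
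\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Decorrelation of Hecke eigenforms]
{Effective decorrelation of Hecke eigenforms with exponent one half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that two distinct holomorphic Hecke eigenforms of level one and
weight $k$ decorrelate at the rate $(\log k)^{-1/2+\eps}$, and that the mass
of a single eigenform equidistributes at the same rate. The best exponent in
the literature was $0.0358\ldots$. The rate improves to
$\exp(-(\log k)^{\delta})$ unless both forms have abnormally small Hecke
eigenvalues at most primes below $\exp(\sqrt{\log k})$. We deduce
equidistribution of the mass and zeros of any linear combination of at most
$(\log k)^{1/2-\eps}$ eigenforms.
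\end{abstract}

\maketitle

\section{Introduction}

How the mass of an eigenfunction spreads out in the semiclassical limit is a
basic question of quantum chaos. For Hecke--Maass forms on the modular
surface, the quantum unique ergodicity (QUE) conjecture of Rudnick and Sarnak
\cite{RS} was proved by Lindenstrauss \cite{Li} and Soundararajan \cite{S1}.
Logarithmic rates were obtained very recently; see \cite{Hu2} and the
references there. For holomorphic eigenforms of weight $k$, Holowinsky and
Soundararajan \cite{HS} reached the rate $(\log k)^{-1/30+\eps}$ by playing a
sieve bound \cite{Ho} against weak subconvexity \cite{S2}. Lester,
Matom\"aki and Radziwi{\l\l} \cite{LMR} made the dependence on the observable
explicit.

The off-diagonal problem, that of decorrelating two different eigenforms, was
taken up by Constantinescu \cite{Co} and Huang \cite{Hu}. For an observable
varying on the scale $1/M$, Huang proved the bound
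$M^{5/3}(\log k)^{-\delta+\eps}$ with $\delta=1.19\times10^{-41}$.
Wattanawanichkul \cite{Wa} refined the weak subconvexity input and obtained
$M^4(\log k)^{-\delta+\eps}$ with $\delta=7/2-2\sqrt3=0.0358\ldots$, on and
off the diagonal and also in the level aspect. To our knowledge this is the
best exponent in the literature. Here we raise it to $1/2$. We keep the sieve,
but replace weak subconvexity by a spectral estimate for a graph defined by
divisibility.

\subsection{Effective decorrelation}

Let $\Gamma=\SL(2,\mathbb Z)$ and $\mathbb X=\Gamma\backslash\mathbb H$, with
measure $\mathrm d\mu=y^{-2}\dd x\dd y$ and standard fundamental domain
$\mathcal F$. Let $H_k$ be an orthonormal basis of Hecke eigenforms for the
cusp forms of weight $k$ on $\Gamma$. For $f,g\in H_k$ put $F=y^{k/2}f$ and
$G=y^{k/2}g$. We consider $\psi\in C_c^\infty(\mathbb X)$ such that, for some
$M\ge1$,
\begin{equation}\label{eq:psi}
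 y^{a+b}\partial_x^a\partial_y^b\psi(z)\ll_{a,b}M^{a+b}
 \qquad(a,b\ge0,\ z\in\mathcal F).
\end{equation}
Nothing else is assumed about the support of $\psi$.

\begin{theorem}\label{thm:main}
Let $f,g\in H_k$ and let $\psi$ satisfy \eqref{eq:psi}. Then
\[
 \langle\psi F,G\rangle=\one_{f=g}\,\frac3\pi\langle\psi,1\rangle
 +O_\eps\big(M(\log k)^{-1/2+\eps}\big).
\]
\end{theorem}

The main step is the following bound, which beats every power of $\log k$
under a mild condition on just one of the two forms.

\begin{theorem}\label{thm:fast}
For each $0<\eta<1/2$ there is $\delta>0$ with the following property. Suppose
that the normalized Hecke eigenvalues of $f\in H_k$ satisfy
\begin{equation}\label{eq:hyp}
 \sum_{p\le\exp((\log k)^{1/2-\eta})}\frac{\lambda_f(p)^2}{p}
 \ge\eta\log\log k.
\end{equation}
Then for every $g\in H_k$ and every $\psi$ satisfying \eqref{eq:psi} with
$M\le\log k$,
\[
 \langle\psi F,G\rangle=\one_{f=g}\,\frac3\pi\langle\psi,1\rangle
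 +O_\eta\big(\exp(-(\log k)^\delta)\big).
\]
\end{theorem}

\begin{remark}
The Lindel\"of hypothesis predicts the error $O_{\psi,\eps}(k^{-1/2+\eps})$.
We do not obtain any power of $k$, and we cannot remove \eqref{eq:hyp} from
Theorem \ref{thm:fast}. When \eqref{eq:hyp} fails for both forms, the sieve
saves a factor of about $1-1/p$ at most primes $p\le\exp(\sqrt{\log k})$. This
is the source of the exponent $1/2$.
\end{remark}

\subsection{Mass and zeros of linear combinations}

As in \cite{Hu}, let $H_k^{(J)}$ be the set of linear combinations of $J$
elements of $H_k$. Huang proved the next two statements with the exponent
$1.19\times10^{-41}$ in place of $1/2$, and with $M^{5/3}$ in place of $M$.

\begin{theorem}\label{thm:QUE}
Let $f\in H_k^{(J)}$ have norm one, and let $\psi$ satisfy \eqref{eq:psi}. Then
\[
 \langle\psi,|F|^2\rangle=\frac3\pi\langle\psi,1\rangle
 +O_\eps\big(JM(\log k)^{-1/2+\eps}\big).
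\]
\end{theorem}

\begin{theorem}\label{thm:zeros}
If $J\le(\log k)^{1/2-\eps}$, then the zeros of any nonzero $f\in H_k^{(J)}$
become equidistributed in $\mathbb X$ for the measure $\frac3\pi\mu$ as
$k\to\infty$.
\end{theorem}

\subsection{Ideas of the proofs}

Holowinsky computes $\langle\psi F,F\rangle$ on a short horocycle and takes
absolute values. We use a horocycle long enough to equidistribute in many
congruence covers. We may then restrict the Fourier expansion of $F$ to
integers with prescribed numbers of prime factors in two ranges, and the period
is merely multiplied by an explicit probability. Hypothesis \eqref{eq:hyp}
keeps that probability from being too small. In particular, integers without
suitable prime factors do not have to be estimated separately.

By multiplicativity we may also multiply both frequencies by a product $D$ of
many primes from the two ranges. An integer arises from many different $D$, so
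the period becomes a bilinear form on a graph of large degree. For a cuspidal
observable we show that this form has a great deal of cancellation. The proof
is carried out for periodic functions and transferred to an interval by a
moment argument, which needs the primes to be below $\exp(\sqrt{\log k})$.

Passing from correlations to divisibility graphs goes back to Tao \cite{Ta}.
The spectral approach by high moments is due to Helfgott and Radziwi{\l\l}
\cite{HR} and was extended to products of primes by Pilatte \cite{Pi}. Padding
the edges with many shared primes is an idea we take from OpenAI's work on
two-point correlations \cite{OA}. See also Hughes \cite{Hg}, who adapts a
method of L\"u, Wang and Wu and bounds moments by a tensor product argument. We
use no results from these papers. Our edge weights are the Fourier coefficients
of a cuspidal function on a long horocycle. Their absolute sum is far too large
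for a count of walks, and the cancellation comes from equidistribution instead.

General observables and general $g$ are reduced to the cuspidal case by the
amplification of Venkatesh and Michel--Venkatesh \cite{Ve,MV}. Finally, the
usual treatment of incomplete Eisenstein series halves the saving of the sieve.
We avoid this loss by unfolding at both $\infty$ and $0$.

\subsection{Plan of the paper}

After the preliminaries in \S\ref{sec:pre}, we prove the sieve bound in
\S\ref{sec:sieve}. The equidistribution estimates are in \S\ref{sec:horo} and
the graph estimate is in \S\ref{sec:graph}. We treat cuspidal observables in
\S\ref{sec:cusp}, prove Theorem \ref{thm:fast} in \S\ref{sec:amp}, and deduce
the other theorems in \S\ref{sec:end}.

\medskip
\textbf{Notation.} We write $L=\log k$ and $e(x)=e^{2\pi ix}$, and assume that
$k$ is large. The letter $C$ denotes an absolute constant and $\eps$ an
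arbitrarily small positive number; both may change from line to line. Implied
constants may depend on $\eps$, $\eta$ and those in \eqref{eq:psi}. We put
$\psi_0=\psi-\frac3\pi\langle\psi,1\rangle$, so that the error term in Theorems
\ref{thm:main} and \ref{thm:fast} is $\langle\psi_0F,G\rangle$.

\section{Preliminaries}\label{sec:pre}

\subsection{Hecke eigenforms}

We may normalize $f\in H_k$ so that
\begin{equation}\label{eq:fourier}
 F(z)=\sqrt y\sum_{m\ge1}\lambda_f(m)w(my)e(mx),\qquad
 w(t)=a_f\,t^{(k-1)/2}e^{-2\pi t},
\end{equation}
where $a_f>0$ and $a_f^2=2\pi^2(4\pi)^{k-1}/(\Gamma(k)L(1,\sym^2f))$. Deligne's
bound is $|\lambda_f(m)|\le\tau(m)$. By \cite{HL} and \cite[Lemma 2]{HS},
\begin{equation}\label{eq:L1}
 \frac1{L(1,\sym^2f)}\ll L,\qquad
 \frac1{L(1,\sym^2f)}\ll L^\eps\prod_{p\le k}
 \Big(1-\frac{\lambda_f(p)^2-1}{p}\Big)^{\!*},
\end{equation}
where the star indicates that the primes $2$ and $3$ are omitted. Holowinsky's
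theorem \cite[Theorem 1.2]{Ho} gives, for $0<|h|\le x$,
\begin{equation}\label{eq:Hol}
 \sum_{m\le x}|\lambda_f(m)\lambda_g(m+h)|\ll
 \frac{\tau(|h|)\,x}{(\log x)^{2-\eps}}\prod_{p\le x}
 \Big(1+\frac{|\lambda_f(p)|}p\Big)\Big(1+\frac{|\lambda_g(p)|}p\Big).
\end{equation}

\subsection{Hecke operators}

Put $\Ht(z)=\max_{\gamma\in\Gamma}\Im\gamma z$. If $U$ is invariant under a
congruence subgroup, $\E[U]$ denotes its mean on the quotient. The mean does
not depend on the subgroup, and is unchanged if $U$ is composed with an element
of $\GL^+(2,\mathbb Q)$.

On functions of level one and any even weight we use the self-adjoint operators
\[
 T_n^*u(z)=n^{-1/2}\sum_{\substack{\alpha\delta=n,\ \beta\bmod\delta\\
 (\alpha,\beta,\delta)=1}}u\Big(\frac{\alpha z+\beta}\delta\Big).
\]
The eigenvalues of $T_p^*$ and $T_{p^2}^*$ on $F$ are $\lambda_f(p)$ and
$\lambda_f(p)^2-1-1/p$. Let $\vartheta=7/64$. By Kim and Sarnak \cite{KS},
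\begin{equation}\label{eq:KS}
 \|T^*_{p^\nu}u\|_2\ll p^{\nu\vartheta}\|u\|_2\qquad(\nu=1,2)
\end{equation}
if $u$ has positive weight, or has weight zero and mean zero. On
$\Gamma_0(N)\backslash\mathbb H$ we use the unnormalized operators
\[
 T_m\Psi(z)=\sum_{ad=m,\ (a,N)=1}\ \sum_{b\bmod d}\Psi\Big(\frac{az+b}d\Big).
\]
The resulting decay of matrix coefficients (see \cite[\S9.1]{Ve}) gives, for
all $m\ge1$,
\begin{equation}\label{eq:mix}
 \|T_m\Psi\|_2\ll N^Cm^{3/4}\|\Psi\|_2\qquad\text{if }\E[\Psi]=0.
\end{equation}

\subsection{Cuspidal functions and long horocycles}

\begin{definition}
A smooth function $\varphi$ on $\Gamma_0(n)\backslash\mathbb H$ is
\emph{admissible of level $n$} if
\begin{equation}\label{eq:adm1}
 (1+\Ht(z))|\varphi(z)|+y|\partial_x\varphi(z)|+y|\partial_y\varphi(z)|
 +y^2|\partial_x^2\varphi(z)|\le1
\end{equation}
for all $z\in\mathbb H$, and if for all $z\in\mathbb H$, $\sigma\in\Gamma$ and
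primes $p\nmid n$,
\begin{equation}\label{eq:adm2}
 \Big|\frac1p\sum_{j\bmod p}\varphi\big(\sigma(z+nj/p)\big)\Big|\le p^{-1/4}.
\end{equation}
\end{definition}

\begin{lemma}\label{lem:adm}
Let $\Psi$ be smooth on $\Gamma_0(n)\backslash\mathbb H$, with
$\Delta^j\Psi\ll_jM^{2j}$ for $j\ge0$. Then the cuspidal projection of $\Psi$
is $O((nM)^C)$ times an admissible function.
\end{lemma}

\begin{proof}
Let $\varphi$ be the projection. By the Sobolev inequality for cuspidal
functions \cite[\S2.4]{MV}, the left side of \eqref{eq:adm1} is
$\ll n^C\|(1+\Delta)^C\varphi\|_2\ll(nM)^C$. The same inequality and
\eqref{eq:mix} give $\|T_p\varphi\|_\infty\ll(nM)^Cp^{3/4}$. Choose
$\sigma'\in\Gamma$ congruent to
$\operatorname{diag}(p,1)\,\sigma\operatorname{diag}(p,1)^{-1}$ modulo $n$. The
sum in \eqref{eq:adm2} consists of $p$ of the $p+1$ terms of
$(T_p\varphi)(\sigma'(pz))$, and the lemma follows.
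\end{proof}

\begin{lemma}\label{lem:long}
If $U$ is $\Gamma_0(N)$-invariant and $0<y_1<1$, then
\[
 \int_{y_1}^{2y_1}\!\!\int_0^1U(z)\dd x\frac{\mathrm dy}y
 =(\log2)\,\E[U]+O\big(N^2y_1^{1/3}\,\E[\Ht\cdot|U|]\big).
\]
\end{lemma}

\begin{proof}
The left side is the integral over $\Gamma_0(N)\backslash\mathbb H$ of $U$
against the sum of $\Im\gamma z$ over those
$\gamma\in\Gamma_\infty\backslash\Gamma_0(N)$ with
$y_1\le\Im\gamma z\le2y_1$. This is a weighted count of the primitive vectors
$(cz+d)/\sqrt y$ with $N\mid c$ in an annulus of radius $\asymp y_1^{-1/2}$. The
shortest vector of the ambient lattice has length $\Ht(z)^{-1/2}$. By M\"obius
inversion and the elementary lattice point estimate, the sum is
$(\log2)/\mu(\Gamma_0(N)\backslash\mathbb H)+O(\Ht(z)y_1^{1/3})$.
\end{proof}

\section{Holowinsky's approach}\label{sec:sieve}

In this section $1\le M\le L$, and
\[
 \cS=\exp\Big(-\sum_{p\le k}
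 \frac{(|\lambda_f(p)|-1)^2+(|\lambda_g(p)|-1)^2}{2p}\Big)\gg L^{-1}.
\]

\begin{lemma}\label{lem:poinc}
Let $1\le U\le L^{10}$. Suppose that $u(z)=\sum_{h\ne0}u_h(y)e(hx)$ is
supported in $y\gg1/U$ and that $u_h(y)\ll\min(1,(MU/h)^2)$. Then
\[
 \int_0^\infty\!\!\int_0^1uF\overline G\dd\mu\ll MU^2L^\eps\cS.
\]
\end{lemma}

\begin{proof}
Insert \eqref{eq:fourier}. The $h$-th term is at most $\|u_h\|_\infty$ times
\[
 a_fa_g\sum_{m'-m=h}|\lambda_f(m)\lambda_g(m')|(mm')^{(k-1)/2}
 \int_{y\gg1/U}y^{k-2}e^{-2\pi(m+m')y}\dd y.
\]
Since $\sqrt{mm'}\le(m+m')/2$, the weight of $|\lambda_f(m)\lambda_g(m')|$ in
the sum is at most $\Gamma(k-1)(4\pi)^{1-k}$, and it decays exponentially once
$m+m'$ exceeds a large multiple of $kU$. By \eqref{eq:L1} and \eqref{eq:Hol},
the display is $\ll\tau(|h|)UL^\eps\cS$ for $|h|\le k$. For $|h|>k$ we use
$\int_{y\gg1/U}\int_0^1|FG|\dd\mu\ll U$. Summing over $h$ gives the lemma.
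\end{proof}

\begin{proposition}\label{prop:sieve}
For all $f,g\in H_k$ we have $\langle\psi_0F,G\rangle\ll ML^\eps\cS$.
\end{proposition}

\begin{proof}
Fix a smooth $1$-periodic function $\rho$ on $\mathbb H$, supported in
$y\ge1/2$ and equal to $1$ for $y\ge2$, with
$\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}\rho(\gamma z)=1$. Then
\[
 \langle\psi_0F,G\rangle=\int_0^\infty\!\!\int_0^1\rho\psi_0F\overline G\dd\mu.
\]
Lemma \ref{lem:poinc} with $U=1$ disposes of the nonzero Fourier modes of
$\rho\psi_0$. As $\psi_0$ has mean zero, the zero mode is $y^2\Phi'(y)$, where
$\Phi$ vanishes for $y\le1/2$ and $y^{j+1}\Phi^{(j)}(y)\ll M^{\max(j-1,0)}$.
Split $\Phi$ smoothly into pieces $\Phi_U$ supported in $y\asymp U$, for
$U=1,2,4,\dots$. By \eqref{eq:fourier} and \eqref{eq:L1}, the mass of $F$ or
$G$ in $y\gg L^{10}$ is $O(L^{-6})$. We may therefore assume $U\le L^{10}$.

Let $\chi$ be the convolution of the indicator function of $[0,1]$ with a smooth
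bump of integral one on $[U,2U]$. Then $\sum_{j\in\mathbb Z}\chi(x+j)=1$ and
$\chi^{(j)}\ll U^{-1-j}$. The contribution of $\Phi_U$ is
\[
 \int_{\mathbb H}F\overline G\dd\varpi,\qquad\text{where }
 \varpi=-\chi(x)\Phi_U(y)\dd x.
\]
Put $z'=x'+iy'=-1/z$. The functions $y,y'$ are coordinates on the quadrant
$x,y>0$. Hence $\varpi=A\dd y+A'\dd y'$ and
\[
 \mathrm d\varpi=\partial_xA\dd x\wedge\mathrm dy
 +\partial_{x'}A'\dd x'\wedge\mathrm dy'
 =u_1(z)\dd\mu(z)+u_2(z')\dd\mu(z'),
\]
say. Since $F\overline G$ is $\Gamma$-invariant, the contribution equals
$\int_{\mathbb H}(u_1+u_2)F\overline G\dd\mu$.

Both $u_i$ have integral zero on every horizontal line. The dilation
$z\mapsto z/U$ carries the support of $\varpi$ into a fixed compact subset of
the quadrant. It follows that $u_1,u_2$ are supported in hyperbolic balls of
bounded radius at heights $U$ and $1/U$ respectively, and that
$(y\partial_x)^ju_i\ll M^j/U$. So the periodization of $u_1$ satisfies the
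hypotheses of Lemma \ref{lem:poinc} with $1$ in place of $U$, and that of
$U^2u_2$ satisfies them with $U$. Each of the $O(\log L)$ pieces contributes
$O(ML^\eps\cS)$.
\end{proof}

\section{Averages along horocycles}\label{sec:horo}

A long piece of horocycle either equidistributes or follows a closed horocycle;
compare \cite{St}. We need a crude form of this principle. Fix a left-invariant
metric on $\SL(2,\mathbb R)$, regard functions on $\mathbb H$ as functions on
this group, and put $\mathbf n(x)=\left(\begin{smallmatrix}1&x\\0&1
\end{smallmatrix}\right)$. The \emph{closed averages} of a left
$\Gamma(N)$-invariant function $\Phi$ are the numbers
$N^{-1}\int_0^N\Phi(\sigma\mathbf n(x)h)\dd x$, with $\sigma\in\Gamma$ and
$h\in\SL(2,\mathbb R)$.

\begin{lemma}\label{lem:princ}
Let $\Phi$ be $\Gamma(N)$-invariant, bounded by $O(1)$ and $O(1)$-Lipschitz,
with all closed averages at most $\epsilon$ in absolute value. Then
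\[
 |\Phi(h)|\le\epsilon+O\big(N/\Ht(hi)\big),\qquad
 \|\Phi\|_\infty\le\epsilon+O\big(N^2\,\E[|\Phi-\E\Phi|^2]^{1/6}\big).
\]
\end{lemma}

\begin{proof}
The point $h$ lies on one of the closed curves above of length $O(N/\Ht(hi))$.
This gives the first bound. Put $H=\E[|\Phi-\E\Phi|^2]^{-1/6}$; we may assume
$2\le H<\infty$ and $\Ht(hi)\le H$. The ball of radius $1/H$ about $h$ then has
normalized measure $\gg(NH)^{-3}$ in the quotient, so
$\Phi(h)-\E\Phi\ll H^{-1}+(NH)^{3/2}H^{-3}$. Finally $|\E\Phi|\le\epsilon$,
because long closed horocycles equidistribute.
\end{proof}

\begin{lemma}\label{lem:orth}
Let $\varphi$ be admissible of level $n\le P$. Let $D\ne D'$ be squarefree
integers whose prime factors exceed $P$. Put $N=nDD'$ and
$\Psi(z)=\varphi(Dz)\overline{\varphi(D'z)}$.
\begin{enumerate}
\item[(a)] For every $z\in\mathbb H$ and every integer $c\ge1$,
\[
 \frac1c\sum_{j\bmod c}\Psi(z+j/c)\ll P^{-1/4}\log^2(2c)+N^Cc^{-1/20}.
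\]
\item[(b)] Let $z\in\mathbb H$ and $E\ge1$ be such that $X=1/(E\Im z)$
satisfies $2\le X\le E^{1/3}$. Then for every interval $I\subset[E,2E]$,
\[
 \sum_{d\in I}\frac{\Psi(dz)}d\ll P^{-1/4}\log^2X+N^CX^{-1/200}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that the closed averages of $\Psi$ are at most $P^{-1/4}$. For
$\sigma\in\Gamma$ we can write
\[
 \Psi(\sigma z)=\varphi(\sigma_1(r_1z+s_1))\,
 \overline{\varphi(\sigma_2(r_2z+s_2))}
\]
with $\sigma_i\in\Gamma$, $s_i\in\mathbb Q$, $r_1\in D\mathbb Q^{\times2}$ and
$r_2\in D'\mathbb Q^{\times2}$. Take a prime $p$ dividing exactly one of $D,D'$.
Then $v_p(r_1)\ne v_p(r_2)$, say $v_p(r_1)<v_p(r_2)$. Choose $t\in\mathbb Q$ with
$v_p(r_1t)=-1$ and $pr_1t,\ r_2t\in n\mathbb Z$. Averaging over $z\mapsto z+jt$,
$0\le j<p$, fixes the second factor and makes the first at most $p^{-1/4}$, by
\eqref{eq:adm2}. This proves the claim.

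(a) Divide $T_m\Psi$ by the number of terms in $T_m$, which lies between $m$ and
$m(1+\log m)$. The quotient is an average of rational translates of $\Psi$, so
it inherits the Lipschitz bound and the bound for closed averages. By Lemma
\ref{lem:princ} and \eqref{eq:mix},
\[
 \|T_m\Psi\|_\infty\ll m\log(2m)\big(P^{-1/4}+N^Cm^{-1/12}\big).
\]
Now apply the M\"obius inversion formula
\[
 \sum_{j\bmod c}\Psi(z+j/c)=\sum_{a\mid c,\ (a,N)=1}\mu(a)\,(T_{c/a}\Psi)(acz).
\]

(b) For $T\ge1$ put $\Phi(h)=\int_0^1\Psi(h(x+i/T))\dd x$. Its closed averages
are at most $P^{-1/4}$. It is $O(1)$-Lipschitz: if $h'$ is within $\epsilon$ of
the identity, then $h'\mathbf n(x)=\mathbf n(x')b$, where $x\mapsto x'$ is
$O(\epsilon)$-close to the identity in $C^1$, and $b$ is lower triangular and
moves $i/T$ by $O(\epsilon)$. By Selberg's eigenvalue bound, the correlation of
$\Psi-\E\Psi$ with its right translate by $\mathbf n(t)$ is
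$O((1+|t|)^{-1/3})$. So $\Phi$ has variance $O(T^{-1/3})$. By Lemma
\ref{lem:princ}, the mean of $\Psi$ on any horizontal segment of hyperbolic
length $T$ is at most
\begin{equation}\label{eq:segment}
 P^{-1/4}+O(N^2T^{-1/18}).
\end{equation}

Put $S=X^{1/10}$. Write $\Re z=a/c+\beta$ with $(a,c)=1$, $c\le X^2$ and
$|\beta|\le1/(cX^2)$. All the points $dz$ have imaginary part $\asymp1/X$.

If $c>S$, cut $I$ into blocks of $c$ consecutive integers. Modulo $1$, and up to
hyperbolic distance $O(1/X)$, the points $dz$ of a block form a set
$\{z_1+j/c\}$, and (a) applies. The leftover terms contribute $O(1/X)$.

If $c\le S$, cut $I$ into progressions modulo $c$ with $\lfloor E/(cS)\rfloor$
terms each. The leftover terms contribute $O(1/S)$. Up to $O(1/S)$, the mean of
$\Psi(dz)$ on a progression is the mean of $\Psi$ on a horizontal segment of
hyperbolic length $\asymp XE|\beta|/S$. If $XE|\beta|\ge S^2$, we use
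\eqref{eq:segment}. Otherwise $|dz-da/c|\ll S^2/X$, so $\Ht(dz)\gg X/S^6$, and
we use the first bound of Lemma \ref{lem:princ}.
\end{proof}

\section{A divisibility graph}\label{sec:graph}

No eigenform appears in this section. Let $K$ be an integer and $R=K^{C_0}$,
where $C_0$ is a sufficiently large absolute integer. Suppose that
\begin{equation}\label{eq:par}
 K\ge\log L,\quad \log P\ge R^2,\quad \log Q\ge R^2\log P,\quad
 R\log Q\le L^{1/2-\eta/2},
\end{equation}
and put
\[
 X=Q^{400K},\qquad Y=Q^{5R},\qquad \Theta=\binom{R+K}{K}.
\]
Let $\cP$ and $\cQ$ be the sets of primes in $(P,P^2]$ and $(Q,Q^2]$. Let
$\omega_\cP(m)$ and $\omega_\cQ(m)$ count the primes of these sets dividing $m$,
and put $\omega=\omega_\cP+\omega_\cQ$. Throughout, $D_1$ denotes a product of
$R$ distinct primes of $\cP$, $D_2$ a product of $R$ distinct primes of $\cQ$,
and $D=D_1D_2\le Q^{3R}$. We write $\one_d$ for the indicator function of the
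multiples of $d$. Let $V_1$ and $V_2$ be the indicator functions of the
conditions
\[
 (\omega_\cP,\omega_\cQ)=(R+K,R)\qquad\text{and}\qquad
 (\omega_\cP,\omega_\cQ)=(R,R+K).
\]
Thus $\sum_D\one_DV_i=\Theta V_i$.

Let $\varphi$ be admissible of level $n\le e^K$. Fix $D_0\le Q^{3R}$ and $y$
with $1\le D_0Xy\le2$, and write $D\sim D_0$ for $D_0<D\le2D_0$. For such $D$,
expand $\varphi(x+iDy)=\sum_h\kappa_D(h)e(hx)$. By \eqref{eq:adm1}, the terms
with $|h|>X^3$ contribute $O(1/X)$. On functions on $\mathbb Z$ define
\[
 (\cN a)(m)=\sum_{D\sim D_0}\one_D(m)\sum_{|h|\le X^3}\kappa_D(h)\,a(m+Dh),
 \qquad \cA=V_2\,\cN\,V_1.
\]
These operators involve shifts by at most $Y$. On $\ell^2(\mathbb Z)$ we have
$\|\cN\|\le Y$ and, by Cauchy--Schwarz, $\|\cA\|\le2\Theta$. We shall improve the
latter bound for sequences that are not too concentrated.

\begin{proposition}\label{prop:graph}
If $a$ is supported on an interval $I$ of length at least $k^{1/2}$, then
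\[
 \|\cA a\|_{\ell^2}^2\ll\Theta^2\Big(K^{-6K}\|V_1a\|_{\ell^2}^2
 +Y^{-2}\sum_{m\in I}\big(1+|a(m)|^4\big)\Big).
\]
\end{proposition}

\subsection{Functions of low degree}

Fix $\theta\in\mathbb R$, and let $\mathfrak P$ be the product of the primes in
$\cP\cup\cQ$. Our operators preserve the space $\cH$ of functions
$e(\theta m)u(m)$ with $u$ periodic modulo $\mathfrak P$. We give $\cH$ the mean
square norm $\|\cdot\|$ and identify it with
$\bigotimes_{p\mid\mathfrak P}L^2(\mathbb Z/p\mathbb Z)$. It has the orthonormal
basis $e_\xi(m)=e((\theta+\xi)m)$, with
$\xi\in\mathfrak P^{-1}\mathbb Z/\mathbb Z$.

Let $N_p$ be the projection onto the span of those $e_\xi$ for which $p$ divides
the denominator of $\xi$, and put $\deg=\sum_pN_p$. A function has \emph{degree
at most $b$} if it lies in the sum of the eigenspaces of $\deg$ with eigenvalue
at most $b$. Since $\one_p$ is the projection onto a unit vector whose component
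along the constants is $p^{-1/2}$, we have the operator inequality
\begin{equation}\label{eq:Ep}
 \one_p\le2N_p+2/p.
\end{equation}

Put $r=\lceil\log Y\rceil$ and $B=C_1Rr$, with $C_1$ a large absolute integer.
By \eqref{eq:par} we have $Q^{120B}\le k^{1/2}$. Let $\|u\|_*^2$ be the supremum
of the mean of $|u|^2$ over intervals of at least $k^{1/2}$ integers. Then
$\|u\|\le\|u\|_*$, and the additive large sieve gives
\begin{equation}\label{eq:ls}
 \|u\|_*\le2\|u\|\qquad\text{if $u$ has degree at most $30B$.}
\end{equation}
For both norms, $\cN$ and its adjoint have operator norm $O(Y)$, while $\cA$ and
its adjoint have operator norm $O(\Theta)$.

Suppose that $|V|\le1$ and that $V(m)$ depends only on $(m,\mathfrak P)$. Then
$V=\sum_{d\mid\mathfrak P}V^\flat(d)\one_d$ with $|V^\flat(d)|\le2^{\omega(d)}$.
Let $V^{(j)}$ be the part of this sum with $\omega(d)<j$. The difference
$V-V^{(j)}$ vanishes where $\omega<j$. Elsewhere it is at most
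$1+\sum_{i<j}2^i\binom\omega i$, so
\begin{equation}\label{eq:brun}
 |V-V^{(j)}|\le4^\omega\one_{\omega\ge j},\qquad
 |V-V^{(j)}|\le4^j\binom\omega j.
\end{equation}

\begin{lemma}\label{lem:approx}
Let $u$ have degree at most $b$, where $B\le b\le6B$. For $i=1,2$ there is $u'$
of degree at most $5b$ with $\|V_iu-u'\|_*\le e^{-b}\|u\|$.
\end{lemma}

\begin{proof}
Take $j=4b$ and $u'=V_i^{(j)}u$. The function $\binom\omega ju$ has degree at
most $5b$, and $\binom\omega j\le16^{-j}32^\omega$. By \eqref{eq:brun} and
\eqref{eq:ls}, the error is at most $2\cdot4^{-j}\|32^\omega u\|$. By
\eqref{eq:Ep},
\[
 \|32^\omega u\|^2\le\Big\langle\prod_p(1+2046N_p+2046/p)u,u\Big\rangle
 \ll46^{2b}\|u\|^2.
\]
Since $46/256<1/e$, the lemma follows.
\end{proof}

\begin{lemma}\label{lem:weight}
On $\cH$ we have $\|e^{\pm\deg}\cA\,e^{\mp\deg}\|\le e^{O(R)}$.
\end{lemma}

\begin{proof}
By Cauchy's formula, $V_i$ is a superposition, of total mass $2^{2R+K}$, of the
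functions $W=\zeta_1^{\omega_\cP}\zeta_2^{\omega_\cQ}$ with
$|\zeta_1|=|\zeta_2|=1/2$. The convolution in the $D$-th term of $\cN$ is bounded
and commutes with $\deg$ and $\one_D$. By Cauchy--Schwarz it is enough to show,
for either sign, that
\[
 \sum_{d\mid\mathfrak P}\|e^{\pm\deg}\one_dWe^{\mp\deg}u\|^2\ll\|u\|^2.
\]
This quadratic form is a tensor product over $p$. Consider the plane in
$L^2(\mathbb Z/p\mathbb Z)$ spanned by $1$ and the Ramanujan sum
$c_p=p\one_p-1$. The local form is the orthogonal sum of the standard form on
the complement of this plane and of a form on the plane with matrix
\[
 \begin{pmatrix}1+O(1/p)&O(p^{-1/2})\\O(p^{-1/2})&1/2+O(1/p)\end{pmatrix}
\]
in the normalized basis. Its norm is $1+O(1/p)$, and
$\sum_{p\mid\mathfrak P}1/p\ll1$.
\end{proof}

\subsection{Cancellation in low degree}

\begin{lemma}\label{lem:key}
If $u\in\cH$ has degree at most $B$, then $\|\cA u\|\le\Theta K^{-3K}\|u\|$.
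\end{lemma}

\begin{proof}
Let $\|u\|=1$, and let $v=V_2v$ be a unit vector. Replace $V_1u$ by the function
$u'$ of degree at most $5B$ from Lemma \ref{lem:approx}. As $e^{-B}\le Y^{-10}$,
\begin{equation}\label{eq:uprime}
 \langle\cA u,v\rangle=\langle\cN u',v\rangle+O(1),\qquad
 \sum_{D_2}\|\one_{D_2}u'\|^2\le2,\qquad \sum_D\|\one_Du'\|^2\le2\Theta.
\end{equation}

\emph{Step 1: a diagonal form.}
Let $\mathcal K=\bigoplus_{D_1}\one_{D_1}\cH$, and let $\cB:\cH\to\mathcal K$ be
the map with components $\one_{D_1}$. The vectors $\sqrt{D_1}\,\one_{D_1}e_\xi$,
with $\xi$ taken modulo $1/D_1$, form an orthonormal basis of $\mathcal K$
indexed by the pairs $(D_1,\xi)$. Put $z=\theta+iy$. For an integer $d\ge1$ let
$M_d$ be the diagonal matrix with entries
\[
 M_d(D_1,\xi)=\one_{D_1d\sim D_0}\,\varphi\big(D_1d(z+\xi)\big).
\]

For a tuple $\bq$ of primes of $\cQ$, write $|\bq|$ for their product. If its
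entries are distinct, let $v[\bq]\in\cH$ be obtained from $v$ by substituting $0$
for the coordinates belonging to these primes. Otherwise put $v[\bq]=0$. Thus
$v[\bq]$ does not depend on those coordinates, and
$\|\one_{|\bq|}v\|^2=\|v[\bq]\|^2/|\bq|$ for distinct entries. Define $u'[\bq]$
likewise; it has degree at most $5B$. On maps $\mathbf w:\cQ^R\to\mathcal K$ put
\[
 \|\mathbf w\|^2=\frac1{R!}\sum_\bq\frac{\|\mathbf w(\bq)\|^2}{|\bq|},\qquad
 (\cM\mathbf w)(\bq)=M_{|\bq|}\mathbf w(\bq).
\]
With $\mathbf u(\bq)=\cB u'[\bq]$ and $\mathbf v(\bq)=\cB v[\bq]$ we have
\begin{equation}\label{eq:diag}
 \langle\cN u',v\rangle=\langle\cM\mathbf u,\mathbf v\rangle+O(\Theta/X),
 \qquad\|\mathbf u\|^2\le2\Theta,\quad\|\mathbf v\|^2=\Theta.
\end{equation}
The error comes from restoring the terms $|h|>X^3$.

\emph{Step 2: the structure of $\mathbf v$.}
Let $\Pi_q$ be the projection onto the Ramanujan sum $c_q$ in the coordinate $q$,
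and put $\cR_1=1-\prod_{q\in\cQ}(1-\Pi_q)$. Let
$\lambda=\sum_{q\in\cQ}1/q\in[\frac12,1]$. Let $A_i$ average over the $i$-th entry
of $\bq$ with probabilities $1/(\lambda q)$, and put $A_I=\prod_{i\in I}A_i$. The
$A_i$ are commuting orthogonal projections. Let $\cR_2$ be the spectral
projection of $\sum_{i\le R}A_i$ for the eigenvalues at least $R/K^7$. It
commutes with $\cR_1$. We claim that
\begin{equation}\label{eq:rest}
 \|(1-\cR_1)(1-\cR_2)\mathbf v\|^2\le\Theta\,(2/K^7)^K.
\end{equation}

Put $\tilde{\mathbf v}(\bq,\bq')=\cB v[\bq,\bq']$ for
$(\bq,\bq')\in\cQ^R\times\cQ^K$. This is a symmetric function of $R+K$
variables. Since $v=V_2v$, it has norm one for the analogous norm on
$\cQ^{R+K}$, and
\[
 \mathbf v(\bq)=\frac1{K!}\sum_{\bq'}\one_{|\bq'|}\tilde{\mathbf v}(\bq,\bq').
\]
Now $\one_q=(1+c_q)/q$, and $1-\cR_1$ kills every term containing some $c_q$.
Hence
\[
 (1-\cR_1)\mathbf v=\frac{\lambda^K}{K!}(1-\cR_1)A_{I_0}\tilde{\mathbf v},
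 \qquad I_0=\{R+1,\dots,R+K\}.
\]
Decompose $\tilde{\mathbf v}$ into the orthogonal components
$\tilde{\mathbf v}_I=A_I\prod_{i\notin I}(1-A_i)\tilde{\mathbf v}$, for
$I\subset\{1,\dots,R+K\}$. Comparing normalizations, we see that the left side
of \eqref{eq:rest} is at most
\[
 \Theta\,\frac{\lambda^K}{K!}\sum_{I\supset I_0,\ |I|<R/K^7+K}
 \|\tilde{\mathbf v}_I\|^2.
\]
By symmetry, $\|\tilde{\mathbf v}_I\|$ depends only on $|I|$. Among the sets of
size $j$, the proportion containing $I_0$ is at most $(j/R)^K$. This proves
\eqref{eq:rest}.

\emph{Step 3: an orthogonality criterion.}
Let $\Pi'$ be the projection onto the span of the $e_\xi$ with at most $5B$
primes of $\cP$ in the denominator, and put $\cT=\cB\Pi'\cB^*$. This positive
semidefinite matrix has nonnegative entries. An entry is nonzero only if its two
indices can be written as $(D_1,\xi)$ and $(D_1',\xi)$ with the same $\xi$. The
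diagonal blocks $D_1=D_1'$ have norm at most $1$. By \eqref{eq:Ep} and
\eqref{eq:par},
\[
 \|\cT\|=\Big\|\Pi'\sum_{D_1}\one_{D_1}\Pi'\Big\|\le(10B+2)^R\le P^{1/5}.
\]
Suppose that diagonal matrices $S_t$ and weights $\rho_t\ge0$ satisfy
\begin{equation}\label{eq:crit}
 \sum_t\rho_t\max_\xi|S_t(D_1,\xi)|^2\le1,\qquad
 \Big|\sum_t\rho_tS_t(D_1,\xi)\overline{S_t(D_1',\xi)}\Big|\le P^{-1/5}
\end{equation}
for all $D_1\ne D_1'$ and all $\xi$. Then
\begin{equation}\label{eq:gram}
 \Big\|\sum_t\rho_tS_t\cT S_t^*\Big\|\le2.
\end{equation}
Indeed, the diagonal blocks have norm at most $1$, and the rest of the matrix is
dominated entry by entry by $P^{-1/5}\cT$. We shall verify \eqref{eq:crit} by
Lemma \ref{lem:orth}, in which now $N=nD_1D_1'\le P^{5R}\le Q^{5/R}$.

\emph{Step 4: the projection $\cR_1$.}
Fix $\bq$ and $q\in\cQ$. If $q$ occurs in $\bq$, then
$\Pi_qM_{|\bq|}\cB u'[\bq]=0$. Otherwise put $\mathcal C=\Pi_qM_{|\bq|}\cB\Pi'$.
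The matrix $\cT$ acts trivially on the coordinate $q$. So on the range of $\Pi_q$,
where we index by the $\xi$ with denominator prime to $q$, we have
\[
 \mathcal C\mathcal C^*=\frac1{q-1}\sum_{t=1}^{q-1}S_t\cT S_t^*,\qquad
 S_t(D_1,\xi)=M_{|\bq|}(D_1,\xi+t/q).
\]
Lemma \ref{lem:orth}(a) with $c=q$ gives \eqref{eq:crit}, so
$\|\mathcal C\|^2\le2$. Moreover $\mathcal C=\mathcal CN_q$ and
$\cR_1\le\sum_q\Pi_q$. By \eqref{eq:uprime},
\begin{equation}\label{eq:R1}
 \|\cR_1\cM\mathbf u\|^2\le\frac2{R!}\sum_\bq\frac1{|\bq|}
 \sum_q\|N_qu'[\bq]\|^2\ll B.
\end{equation}

\emph{Step 5: the projection $\cR_2$.}
Let $s=1300K$ and let $I\subset\{1,\dots,R\}$ have $s$ elements. Fix the entries
of $\bq$ outside $I$, and call their product $d_0$. The product $d$ of the entries
in $I$ is at least $Q^s$, and takes any given value with probability at most
$2^ss!/d$. Consider the operator $\mathcal C=A_I\cM\cB\Pi'$ on functions of these
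$s$ entries, with the probability measure above. By positivity,
\[
 \mathcal C\mathcal C^*\le2^ss!\sum_{d\ge Q^s}\frac1d\,M_{d_0d}\cT M_{d_0d}^*,
\]
where $d$ now runs over all integers. In \eqref{eq:crit}, the variable $d$ is
confined to an interval in $(E,2E]$, with $E=D_0/(D_1d_0)$ and $2E\ge Q^s$. This
gives the first condition. For the second we apply Lemma \ref{lem:orth}(b) at the
point $d_0(z+\xi)$. The parameter called $X$ there is $D_1/(D_0y)$, which lies
between our $X$ and $XQ\le E^{1/3}$. Hence \eqref{eq:gram} holds, and
$\|A_I\cM\mathbf u\|^2\ll2^ss!$. Since $\cR_2$ is at most $(2K^7)^s$ times the
average of the $A_I$ with $|I|=s$, we get
\begin{equation}\label{eq:R2}
 \|\cR_2\cM\mathbf u\|^2\le K^{O(K)},
\end{equation}
with an absolute constant in the exponent that does not depend on $C_0$.

Finally $1=\cR_1+\cR_2(1-\cR_1)+(1-\cR_1)(1-\cR_2)$. By \eqref{eq:diag},
\eqref{eq:rest}, \eqref{eq:R1}, \eqref{eq:R2} and $B\le L\le e^K$,
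\[
 \langle\cA u,v\rangle\ll\Theta^{1/2}K^{O(K)}+\Theta(2/K^7)^{K/2}+\Theta/X.
\]
As $\Theta\ge(R/K)^K=K^{(C_0-1)K}$, the right side is $o(\Theta K^{-3K})$ once
$C_0$ is large enough.
\end{proof}

\subsection{Proof of Proposition \ref{prop:graph}}

Put $\Lambda=\Theta K^{-3K}$, so that $1\le\Lambda\le\Theta\le e^{O(R)}$. Let
$\Pi$ be the projection onto the functions of degree at most $B$. Let
$\cA_t=\cA$ for odd $t$ and $\cA_t=\cA^*$ for even $t$. Define
\[
 u_0(m)=e(\theta m),\qquad u_t=\Pi\cA_tu_{t-1}\qquad(1\le t\le2r).
\]
By Lemma \ref{lem:key}, the operator $\Pi\cA\Pi$ and its adjoint have norm at
most $\Lambda$. So $\|u_t\|\le\Lambda^t$. Lemma \ref{lem:weight} gives
$\|e^{\deg}\cA_tu_{t-1}\|\le e^{O(Rr)}$, and therefore
\[
 \|\cA_tu_{t-1}-u_t\|\le e^{-B+O(Rr)}.
\]
Apply Lemma \ref{lem:approx} to each of the two factors $V_i$ in $\cA_t$, noting
that $\cN$ and $\cN^*$ raise the degree by at most $2R\le B$. We find that
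$\cA_tu_{t-1}$ is within $Ye^{-B+O(Rr)}$, in the norm $\|\cdot\|_*$, of a
function of degree at most $30B$. By \eqref{eq:ls},
\[
 \|\cA_tu_{t-1}-u_t\|_*\le Ye^{-B+O(Rr)}.
\]
Each later step multiplies this error by $O(\Theta)$. If $C_1$ is large enough,
the errors add up to at most $1$. Hence
$\|(\cA^*\cA)^ru_0\|_*\ll\Lambda^{2r}$, uniformly in $\theta$.

Let $\mathbf k(m,m')$ be the kernel of $(\cA^*\cA)^r$ on $\mathbb Z$. It is
supported on $|m-m'|\le2rY$. Let $I'$ be the $2rY$-neighbourhood of $I$.
Integrating the square of the last bound over $\theta\in[0,1]$ gives
\[
 \sum_{m\in I'}\sum_{m'}|\mathbf k(m,m')|^2\ll|I|\Lambda^{4r}.
\]
Write $V_1a=a'+a''$, where $a'$ is the part with $|a(m)|\le Y$. By
Cauchy--Schwarz, $\|(\cA^*\cA)^ra'\|_{\ell^2}^2\ll|I|Y^4\Lambda^{4r}$. With
$\Lambda'=e^2\Lambda$, the spectral theorem gives
$\cA^*\cA\le\Lambda'^2+\Lambda'^{2-4r}(\cA^*\cA)^{2r}$. Since $e^r\ge Y$,
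\[
 \|\cA a'\|_{\ell^2}^2\ll\Lambda^2\big(\|V_1a\|_{\ell^2}^2+|I|Y^{-4}\big).
\]
For the other part, $\|\cA a''\|_{\ell^2}^2\ll\Theta^2Y^{-2}\sum_m|a(m)|^4$.
\qed

\section{Cuspidal observables}\label{sec:cusp}

\begin{proposition}\label{prop:cusp}
There is $\delta_0=\delta_0(\eta)>0$ such that the following holds with
$K=\lfloor L^{\delta_0}\rfloor$. If $f$ satisfies \eqref{eq:hyp} and $\varphi$ is
admissible of level $n\le e^K$, then
\[
 \mathfrak c:=\E\big[\varphi(z)F(nz)\overline{F(z)}\big]\ll e^{-K}.
\]
\end{proposition}

\begin{proof}
Write $\lambda=\lambda_f$. At most $\log L$ of the intervals
$(2^{2^i},2^{2^{i+1}}]$ meet the range in \eqref{eq:hyp}, and the sum of
$\lambda(p)^2/p$ over each is $O(1)$. So this sum is at least $\eta/2$ for
$\gg\eta\log L$ of them. Let $(P,P^2]$ be the middle one among these and
$(Q,Q^2]$ the last. For an absolute $c\in(0,1)$ we have
\[
 \log P\ge L^{c\eta},\qquad L^{c\eta}\log P\le\log Q\le L^{1/2-\eta}.
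\]
Thus \eqref{eq:par} holds with $\delta_0=c\eta/(2C_0)$, and we use the notation
of \S\ref{sec:graph}. Put $\Sigma=\sum_D\lambda(D)^2/D$, so that
$\Sigma\ge R^{-3R}$. Choose $D_0$ with
\begin{equation}\label{eq:window}
 \sum_{D\sim D_0}\lambda(D)^2/D\gg\Sigma/L,
\end{equation}
and put $y_0=1/(D_0X)$. We shall evaluate one bilinear form in two ways.

For a sequence $\beta$ of polynomial growth, let $F[\beta]$ be the series
\eqref{eq:fourier} with $\beta$ in place of $\lambda_f$. We have
$\int w^2\ll L$ and $\max w^2\ll Lk^{-1/2}$. Restricting $w$ to
$|t-k/4\pi|\le Lk^{1/2}$ changes every quantity below by $O(k^{-100})$, and we do
so freely. Up to this error, for $y_1\ge k^{-1/2}$,
\begin{equation}\label{eq:ms}
 \int_{y_1}^{2y_1}\!\!\int_0^1|F[\beta]|^2\dd x\frac{\mathrm dy}y
 \ll L\sum_{m\le k^2}\frac{|\beta(m)|^2}m.
\end{equation}

Let $\lambda^*$ be the multiplicative function that agrees with $\lambda$, except
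that $\lambda^*(p^i)=\lambda(p)$ for $p\mid\mathfrak P$ and $i\ge1$. Let
$\lambda_D$ agree with $\lambda^*$, except that $\lambda_D(p^i)=1$ for $p\mid D$.
Both are bounded by $\tau$, and $\lambda^*(Dm)=\lambda(D)\lambda_D(m)$. For
$y_0\le y\le2y_0$ put
\[
 a_y(m)=\sqrt y\,\lambda^*(m)w(my),\qquad
 b_y(m)=\sqrt{ny}\,\one_n(m)\lambda^*(m/n)w(my),
\]
and write $\cA_y$ for the operator of \S\ref{sec:graph}. We study
\[
 \mathcal I=\int_{y_0}^{2y_0}\langle\cA_ya_y,b_y\rangle\frac{\mathrm dy}y.
\]

\emph{The upper bound.} From $\Theta V_i=\sum_D\one_DV_i$ and \eqref{eq:ms},
\[
 \int_{y_0}^{2y_0}\big(\|V_1a_y\|^2_{\ell^2}+\|V_2b_y\|_{\ell^2}^2\big)
 \frac{\mathrm dy}y\ll L^C\Sigma/\Theta.
\]
Apply Proposition \ref{prop:graph} to $a_y/(\sqrt y\max w)$, which is supported
on an interval of length $2Lk^{1/2}/y$. After rescaling and integrating, its last
term contributes $O(\Theta^2Y^{-2}L^C)$, which is smaller than
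$\Theta K^{-6K}\Sigma$. By Cauchy--Schwarz,
\begin{equation}\label{eq:upper}
 \mathcal I\ll K^{-3K}L^C\Sigma.
\end{equation}

\emph{The evaluation.} Put $V_{i,D}(m)=V_i(Dm)$. As $n$ is prime to
$\mathfrak P$, the definition of $\cA_y$ gives
$\mathcal I=\sum_{D\sim D_0}\lambda(D)^2\mathcal I_D/D$, where
\[
 \mathcal I_D=\int_{Dy_0}^{2Dy_0}\!\!\int_0^1\varphi(z)\,
 \overline{F[\lambda_DV_{1,D}](z)}\,F[\lambda_DV_{2,D}](nz)\dd x
 \frac{\mathrm dy}y+O(L^C/X).
\]
We have $\lambda_D(m)=\lambda(m)$ unless $(m,D)>1$, or $p^2\mid m$ for some
$p\mid\mathfrak P$. By \eqref{eq:ms}, replacing $\lambda_D$ by $\lambda$ costs
$O(L^CP^{-1/2})$. Next replace $V_{i,D}$ by its truncation $V_{i,D}^{(j)}$ with
$j=6K$. By \eqref{eq:brun}, \eqref{eq:ms} and
\[
 \sum_{\substack{m\le k^2\\ \omega(m)\ge j}}\frac{\tau(m)^216^{\omega(m)}}m
 \le K^{-j}\sum_{m\le k^2}\frac{\tau(m)^2(16K)^{\omega(m)}}m
 \le K^{-6K}e^{O(K)},
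\]
this costs $K^{-3K}e^{O(K)}$.

We are left with the functions $F_d=F[\lambda\one_d]$ for $d\mid\mathfrak P$ and
$\omega(d)<j$. Write $B_pF(z)=F(pz)$. The Hecke relations give
\[
 F_d=\prod_{p\mid d}\big(\lambda(p)p^{-1/2}B_p-p^{-1}B_p^2\big)F,\qquad
 \E[|F_d|^2]\le\prod_{p\mid d}\frac9p.
\]
There are at most $Q^{24K}$ pairs $(d,d')$, and
$\varphi(z)\overline{F_d(z)}F_{d'}(nz)$ has level at most $Q^{49K}$. Since
$Dy_0\le2/X$, Lemma \ref{lem:long} and \eqref{eq:adm1} give
\[
 \mathcal I_D=(\log2)\sum_{\omega(d),\omega(d')<j}V_{1,D}^\flat(d)
 V_{2,D}^\flat(d')\,\mathfrak c(d,d')+O\big(K^{-3K}e^{O(K)}\big),
\]
where $\mathfrak c(d,d')=\E[\varphi(z)\overline{F_d(z)}F_{d'}(nz)]$.

If $p$ divides exactly one of $d,d'$, we can take the trace down to a level prime
to $p$. This replaces $\lambda(p)p^{-1/2}B_p-p^{-1}B_p^2$ by the scalar
\[
 \nu_p=\frac{\lambda(p)^2}{p+1}-\frac{\lambda(p)^2-1-1/p}{p(p+1)}
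 =\frac{(p-1)\lambda(p)^2}{p(p+1)}+\frac1{p^2}.
\]
So with $\nu_d=\prod_{p\mid d}\nu_p$ and $d_0=(d,d')$ we have
$\mathfrak c(d,d')=\nu_{d/d_0}\nu_{d'/d_0}\mathfrak c(d_0,d_0)$. If $p\mid d_0$,
then $F_{d_0}$ has period $1/p$, and \eqref{eq:adm2} gives
$|\mathfrak c(d_0,d_0)|\le P^{-1/4}\prod_{p\mid d_0}9/p$. We may therefore
replace every $\mathfrak c(d,d')$ by $\nu_d\nu_{d'}\mathfrak c$, at a total cost
$O(P^{-1/4})$. Dropping the conditions $\omega(d),\omega(d')<j$ then costs
$O(C^j/j!)$.

The completed sum $\pi_{i,D}=\sum_dV^\flat_{i,D}(d)\nu_d$ is a probability.
Select each prime $p\mid\mathfrak P/D$ independently with probability $\nu_p$.
Then $\pi_{1,D}$ is the probability of selecting exactly $K$ primes of $\cP$ and
none of $\cQ$, and $\pi_{2,D}$ is the same with the two sets exchanged. On each
set the $\nu_p$ are $O(1/P)$ and have sum between $\eta/3$ and $O(1)$. Hence
$\pi_{i,D}\gg(\eta/4)^K/K!$, and we have shown that
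\[
 \mathcal I_D=(\log2)\,\pi_{1,D}\pi_{2,D}\,\mathfrak c
 +O\big(K^{-3K}e^{O(K)}\big),\qquad
 \pi_{1,D}\pi_{2,D}\ge K^{-2K}e^{-O(K)}.
\]
Summing over $D$ and comparing with \eqref{eq:window} and \eqref{eq:upper}, we
obtain $|\mathfrak c|\le K^{-K}e^{O(K)}$.
\end{proof}

\section{Proof of Theorem \ref{thm:fast}}\label{sec:amp}

\subsection{Amplification}

Let $K$ be as in Proposition \ref{prop:cusp}, and put $Z=e^{\sqrt K}$. Any fixed
power of $L$ or of $M$ is $O(Z^\eps)$. For every prime $l$, one of $T_l^*$ and
$T_{l^2}^*$ has eigenvalue at least $1/2$ in absolute value on $G$. So there are
$\nu\in\{1,2\}$ and a set $\mathcal L$ of $\gg Z/\log Z$ primes
$l\equiv3\pmod4$ in $[Z,2Z]$ such that every $T^*_{l^\nu}$ with $l\in\mathcal L$
has this property.

For distinct $l,l'\in\mathcal L$ put $n=(ll')^\nu$ and
\[
 \Psi_n(z)=\psi_0(nz)\overline{\psi_0(z)},\qquad
 \Phi_n(z)=F(nz)\overline{F(z)}.
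\]
Integrals and norms below are taken over $\Gamma_0(n)\backslash\mathbb H$ with
respect to $\mu$. Apply $\sum_l\pm T^*_{l^\nu}$ to $\psi_0F$, with the signs of
the eigenvalues on $G$. Cauchy--Schwarz and \eqref{eq:KS} give
\begin{equation}\label{eq:amp}
 |\mathcal L|^2|\langle\psi_0F,G\rangle|^2\ll Z^{1+4\vartheta}
 +\sum_{l\ne l'}n^{-1/2}\Big|\int\Psi_n\Phi_n\Big|.
\end{equation}
We split $\Psi_n$ into its constant, cuspidal and Eisenstein parts. By
\eqref{eq:KS}, the constant part contributes $O(n^{-1/2+\vartheta})$ to each term.
By Lemma \ref{lem:adm} and Proposition \ref{prop:cusp}, the cuspidal part
contributes $O(Z^Ce^{-K})$. We shall show that
\begin{equation}\label{eq:eis}
 \sum_{l\ne l'}n^{-1/2}\Big|\int\Psi_n^{\rm Eis}\,\Phi_n\Big|\ll Z^{15/8+\eps}.
\end{equation}
Then \eqref{eq:amp} gives $\langle\psi_0F,G\rangle\ll Z^{-1/16+\eps}$, which
proves Theorem \ref{thm:fast} with $\delta=\delta_0/3$.

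\subsection{Unfolding}

The cusps of $\Gamma_0(n)$ correspond to factorizations $n=\alpha\delta$ together
with a reduced residue $\beta$ modulo $r=(\alpha,\delta)$. Put $\alpha'=\alpha/r$
and $\delta'=\delta/r$. The cusp has width $\delta'$. For $u$ of level one, the
function $u(nz)\overline{u(z)}$ is given at this cusp by
$u((\alpha z+\beta)/\delta)\overline{u(z)}$. Note that $r\mid ll'$, and that $r=1$
if $\nu=1$. For a character $\chi$ modulo $r$ define
\[
 U(\alpha,\chi;s)=\phi(r)^{-1/2}\sum_\beta\chi(\beta)
 \int U\,E_{\alpha,\beta}(\cdot,s),
\]
where $\phi$ is Euler's function and $E_{\alpha,\beta}$ is the Eisenstein series
of the cusp. For $U=\Psi_n$ we first subtract the constant that makes it compactly
supported. By Parseval's identity,
\begin{equation}\label{eq:pars}
 \int\Psi_n^{\rm Eis}\Phi_n\ll\sum_{\alpha\mid n}\sum_{\chi\bmod r}
 \int_{\mathbb R}|\Psi_n(\alpha,\bar\chi;\tfrac12-it)|\,
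 |\Phi_n(\alpha,\chi;\tfrac12+it)|\dd t.
\end{equation}

Suppose that the two factors of $U$ have Fourier coefficients
$\lambda_i(h)h^{-1/2}W_i(hy)$ for $h>0$, where $\lambda_i$ are the eigenvalues of
Hecke eigenforms $\pi_i$ of level one. Unfolding shows that the positive
frequencies contribute to $\int UE_{\alpha,\beta}$ the quantity
\[
 (\alpha'\delta')^{1/2-s}\,\mathcal G(s)\sum_{j\ge1}
 \frac{\lambda_1(\delta'j)\lambda_2(\alpha'j)e(\beta j/r)}{j^s},\qquad
 \mathcal G(s)=\int_0^\infty W_1\overline{W_2}\,y^{s-2}\dd y.
\]
Let $\chi$ be induced by the primitive character $\chi_1$ modulo $r_1$. The sum
$\sum_\beta\chi(\beta)e(\beta j/r)$ is $\sqrt{r_1}\,\bar\chi_1(j)c_{r/r_1}(j)$
times a constant of modulus one, where $c_{r/r_1}$ is the Ramanujan sum. We obtain
an Euler product. It differs from
$\sum_j\lambda_1(j)\lambda_2(j)\bar\chi_1(j)j^{-s}$ only at the primes dividing
$ll'/r_1$. Estimating those factors by the Kim--Sarnak bound, we find that on
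$\Re s=1/2$ the contribution to $U(\alpha,\chi;s)$ is
\begin{equation}\label{eq:RSbound}
 \ll|\mathcal G(s)|\Big(\frac{ll'}{r_1}\Big)^{2\vartheta}
 \frac{|L(s,\pi_1\times\pi_2\times\bar\chi_1)|}{|L(2s,\bar\chi_1^2)|}.
\end{equation}
As $l\equiv l'\equiv3\pmod4$, the character $\chi_1^2$ is principal or not real.
Hence $1/L(2s,\bar\chi_1^2)\ll\log(Z|s|)$.

For $U=\Phi_n$ we may replace $\vartheta$ by $0$. We have
$\mathcal G(s)\ll Lk^{-1/2}$ by \eqref{eq:L1}, and the numerator is
$L(s,\bar\chi_1)L(s,\sym^2f\times\bar\chi_1)$. Burgess's bound \cite{Bu} is
$L(s,\bar\chi_1)\ll|s|r_1^{3/16+\eps}$. The second factor is entire \cite{GJ}, has
analytic conductor $\ll k^2r_1^3|s|^3$, and has coefficients bounded by the
ternary divisor function. The approximate functional equation and the
multiplicative large sieve \cite[Theorems 5.3 and 7.13]{IK} therefore give, for
$1\le x\le4Z^2$,
\begin{equation}\label{eq:ls3}
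 \sum_{r_1\le x}\ \sum_{\chi_1\bmod r_1}^{\rm prim}
 |L(s,\sym^2f\times\chi_1)|^2\ll(x^2+kx^{3/2})L^C|s|^C
 \ll kx^{3/2}Z^\eps|s|^C.
\end{equation}
In particular $\Phi_n(\alpha,\chi;s)\ll(Z|s|)^C$. Since
$\Delta^j\Psi_n\ll_jM^{2j}$, Parseval's identity shows that the range
$|t|>Z^\eps$ in \eqref{eq:pars} is negligible. From now on $|t|\le Z^\eps$.

\subsection{Principal characters}

For principal $\chi$, \eqref{eq:RSbound} and \eqref{eq:ls3} give
$\Phi_n(\alpha,\chi;s)\ll Z^\eps$. The sums $\sum_\beta E_{\alpha,\beta}(z,s)$ with
$\alpha\mid n$ span the same space as the series $E(dz,s)$ with $d\mid n$. So the
corresponding part of $\Psi_n$ lies in the sum of the spaces
\[
 \mathcal O_d=\{u(dz):u\in L^2(\mathbb X),\ \E[u]=0\}\qquad(d\mid n).
\]
There are at most nine of these. By \eqref{eq:KS}, unit vectors in different ones
have inner product $O(Z^{-1/4})$.

Suppose that $l\mid n/d$. Then $\overline{\psi_0(z)}u(dz)$ has level $n/l$. Taking
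the normalized trace to that level replaces $\psi_0(nz)$ by an average of $\psi_0$
over $l$ or $l+1$ Hecke neighbours. This average has root mean square
$O(Z^{-1/4})$ by \eqref{eq:KS}. So the projection of $\Psi_n$ to $\mathcal O_d$ has
norm $O(n^{1/2}Z^{-1/4})$. The Fricke involution reduces the remaining case
$l\mid d$ to this one. Hence principal characters contribute $O(Z^{7/4+\eps})$ to
\eqref{eq:eis}.

\subsection{Nonprincipal characters}

Here $\nu=2$ and $n\asymp Z^4$. A conductor $r_1=ll'$ arises from two pairs
$(l,l')$, and a prime conductor from $O(Z)$ pairs. By Burgess's bound and
\eqref{eq:ls3},
\begin{equation}\label{eq:Phi}
 \sum_{l\ne l'}\sum_\alpha\sum_{\chi\ne1}|\Phi_n(\alpha,\chi;s)|^2
 \ll Z^\eps\big(Z^{3/4+3}+Z^{1+3/8+3/2}\big)\ll Z^{15/4+\eps}.
\end{equation}

In $\Psi_n(\alpha,\chi;s)$ the zero frequency drops out, because its contribution
does not depend on $\beta$. For the other frequencies we insert the spectral
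expansion of $\psi$ in each factor. Then $\pi_1,\pi_2$ run over the Hecke--Maass
cusp forms and unitary Eisenstein series of level one, with spectral parameters
$t_1,t_2$. The weights have total mass $M^{O(1)}$, even after multiplication by a
fixed power of $T=1+|t_1|+|t_2|$. In $1/2\le\Re s\le2$ the function
$\mathcal G(s)$ is holomorphic and $O(T^C)$, and the quotient of $L$-functions has
no pole, since $\chi_1\ne1$. So \eqref{eq:RSbound} applies, to the negative
frequencies as well as the positive ones.

The function $L(s,\pi_1\times\pi_2\times\chi_1)$ has conductor $r_1^4$.
Rankin--Selberg theory for $\sym^2\pi_i$ gives
$\sum_{j\le x}|\lambda_i(j)|^4\ll T^Cx^{1+\eps}$. As in \eqref{eq:ls3} we get
\[
 \sum_{1<r_1\le x}\ \sum_{\chi_1\bmod r_1}^{\rm prim}
 |L(s,\pi_1\times\pi_2\times\chi_1)|^2\ll x^{2+\eps}(T|s|)^C.
\]
By Minkowski's inequality,
\begin{equation}\label{eq:Psi}
 \sum_{l\ne l'}\sum_\alpha\sum_{\chi\ne1}|\Psi_n(\alpha,\chi;s)|^2
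 \ll Z^\eps\big(Z^4+Z^{3+4\vartheta}\big)\ll Z^{4+\eps}.
\end{equation}
By \eqref{eq:Phi}, \eqref{eq:Psi} and Cauchy--Schwarz, nonprincipal characters
contribute $O(Z^{-2+15/8+2+\eps})$ to \eqref{eq:eis}. This completes the proof of
\eqref{eq:eis}, and of Theorem \ref{thm:fast}. \qed

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:QUE} and \ref{thm:zeros}}
\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The bound is trivial for $M>L$, so let $M\le L$. Fix a small $\eta>0$. If $f$ or
$g$ satisfies \eqref{eq:hyp}, we apply Theorem \ref{thm:fast}, using
$\langle\psi F,G\rangle=\overline{\langle\bar\psi G,F\rangle}$ in the second case.
Otherwise put $x=\exp(L^{1/2-\eta})$. By Cauchy--Schwarz,
\[
 \sum_{p\le k}\frac{(|\lambda_f(p)|-1)^2}p\ge\sum_{p\le x}\frac{1-2|\lambda_f(p)|}p
 \ge\Big(\frac12-\eta-2\sqrt\eta\Big)\log L-O(1),
\]
and the same holds for $g$. Hence $\cS\ll L^{-1/2+3\sqrt\eta}$. Proposition
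\ref{prop:sieve} gives the theorem when $\eta$ is small enough in terms of $\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:QUE}]
Write $f=\sum_{j\le J}c_jf_j$ with distinct $f_j\in H_k$ and $\sum|c_j|^2=1$. Then
$\langle\psi_0F,F\rangle=\sum_{i,j}c_i\bar c_j\langle\psi_0F_i,F_j\rangle$ and
$\sum_{i,j}|c_ic_j|\le J$. Apply Theorem \ref{thm:main} to each term.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:zeros}]
Normalize $f$ to have norm one. Rudnick \cite[Theorem 1.2]{Ru} showed that the
zeros equidistribute provided that the mass does and that the order of vanishing at
$\infty$ is $o(k)$. The first condition is Theorem \ref{thm:QUE}. The second
follows from the first, as Kimmel observed (see \cite{Hu}). Indeed, suppose that
the order is at least $ck$ along a subsequence, with $0<c<1$. For $m\ge ck$ and
$y\ge1/c$, doubling $y$ multiplies $y^ke^{-4\pi my}$ by at most $e^{-k}$. By
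Parseval's identity the mass of $F$ in $y\ge2/c$ is then $O(e^{-k})$, which
contradicts Theorem \ref{thm:QUE}.
\end{proof}

\end{document}
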